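# Gibbs states of the 2D sticky disc model on the lattice: Gaussian fluctuations about the Wulff shape and scaling laws down to zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the canonical Gibbs ensemble of $N$ sticky discs on the triangular lattice at all sufficiently low temperatures, including zero. For inverse temperatures $\beta_0\le\beta\ll N^{1/4}$ the crystal is shown to deviate from its Wulff shape by an area of exact order $N^{3/4}\beta^{-1/2}$, and we identify the limit law. At fixed temperature, and uniformly up to $\beta=(\log N)^2$, its whole boundary converges after rescaling to an explicit Gaussian process. The deviation from a regular hexagon changes its scaling at $\beta\sim N^{1/6}$ and at $\beta\sim N^{1/4}$. In particular, for most $N$ a typical ground state deviates by $\sim N^{5/8}$ particles, far fewer than the maximal number $\sim N^{3/4}$.

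## 1 Introduction

A crystal takes its Wulff shape only in the limit of infinitely many atoms. A basic question is how far a finite crystal is from this shape, and how the answer depends on temperature.

For the sticky disc model much is known about minimizers of the energy. They are subsets of the triangular lattice [Har, HR] and approach a regular hexagon [AFS]. Schmidt [Sch] proved that their largest possible deviation from the hexagon is of order $N^{3/4}$. This law has been sharpened and carried over to other lattices [DPS, CL, MS]. Schmidt also asked what remains of it at low positive temperature, where he expected large entropic effects and a more regular dependence on $N$.

In this paper we answer this question for discs on the lattice. Let $\mathcal L$ be the triangular lattice with unit spacing, and let $\omega=\sqrt3/2$ be the area of its Voronoi cells. To keep the particles from evaporating we place them on the torus $\mathbb T=\mathcal L/M\mathcal L$, where $10\sqrt N\le M\le\kappa\sqrt N$ and $\kappa$ is fixed. An $N$-point set $S\subset\mathbb T$ has sticky disc energy $E(S)=-6N+\#\partial S$, where $\partial S$ is the set of bonds between occupied and empty sites. The canonical ensemble is
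$$\mathbb P_{N,\beta}(S)\propto e^{-\beta E(S)} .$$
This is the Ising model at fixed magnetization. We allow $\beta$ to depend on $N$. The value $\beta=\infty$ gives the uniform distribution on ground states.

The union of the cells of $S$ is bounded by disjoint polygons on the honeycomb lattice, called contours. The *droplet* $D$ is the region enclosed by the contour of largest diameter. Let $W$ be the Wulff shape at inverse temperature $\beta$. Its support function $\tau(\theta)$ is the surface tension, in units of the temperature, at the normal $n(\theta)=(\cos\theta,\sin\theta)$. If $\rho$ is the density of the vapour at coexistence, the expected droplet is $RW$, where
$$R^2|W|=\omega\,\frac{N-\rho M^2}{1-2\rho},\qquad R\asymp\frac{\sqrt N}{\beta}. \tag{1}$$
We measure deviations by
$$\Delta^W=\min_{z}|D\triangle(RW+z)|,\qquad \Delta^{\rm hex}=\inf_K|D\triangle K|,$$
where $K$ runs over the regular hexagons with sides in the lattice directions. For random quantities, $A\asymp B$ means that $A/B$ and $B/A$ are bounded in probability. Our main results, for a constant $\beta_0=\beta_0(\kappa)$, are the following.

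- For $\beta_0\le\beta\le(\log N)^2$ the boundary of $D$ is obtained from that of $RW$, up to translation, by a normal displacement which is asymptotically $\sqrt R\,G_\beta(\theta)$ (Theorem 2.8). Here $G_\beta$ is the centred Gaussian process with covariance
$$\frac{\tau(\theta)\tau(\theta')}{2|W|}-\frac1{2\pi}+\frac1\pi\sum_{k\ge2}\frac{\cos k(\theta-\theta')}{k^2-1}. \tag{2}$$

- For $\beta_0\le\beta\ll N^{1/4}$ we have
$$\Delta^W\asymp N^{3/4}\beta^{-1/2},\qquad \Delta^{\rm hex}\asymp N\beta^{-2}+N^{3/4}\beta^{-1/2},$$
with an explicit limit law for $\Delta^W$ (Theorem 3.2). So the $N^{3/4}$ law holds at every fixed low temperature, for all large $N$ and for typical configurations. The two terms in $\Delta^{\rm hex}$ balance at $\beta\sim N^{1/6}$.

- For $\beta\ge7N^{1/4}$ the system is in a ground state with high probability, and the arithmetic of $N$ takes over. If
$$r(N)=\tfrac1{12}\big(\lceil\sqrt{12N-3}\rceil^2-12N+3\big)$$
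tends to infinity, then $\Delta^{\rm hex}\asymp N^{1/2}r(N)^{1/4}$ (Theorem 3.3). For most $N$ this is $N^{5/8}$.

The Wulff construction for the square lattice Ising model is due to Dobrushin, Kotecký and Shlosman [DKS], and to Ioffe and Schonmann [IS] up to the critical temperature. For a droplet of diameter $\ell$ they bound the displacement of the boundary by $\ell^{3/4}\sqrt{\log\ell}$. Alexander [Al] obtained $\ell^{2/3}(\log\ell)^{1/3}$ for random cluster droplets and pointed out that the fluctuations should be Gaussian and of order $\ell^{1/2}$. Hammond [Ham] determined their local roughness. Dobrushin and Hryniv [DH] proved a Gaussian limit for an open interface with fixed endpoints and prescribed area. Theorem 2.8 gives the order $\ell^{1/2}$ and the Gaussian limit for the closed contour in the canonical ensemble, uniformly in the temperature. Gaussian theories of island fluctuations are familiar in surface physics, see e.g. [SGE].

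We use cluster expansions [KP], the device of making the cluster terms positive [DKS, IST], cone decompositions [CIV], and Fourier analysis of tilted interfaces as in [DH]. The new step is to cut the closed contour into six arcs on which the area is a linear functional. The nonlinear part of the area then becomes a quadratic form in six variables, which can be controlled uniformly as the facets form. Near zero temperature the corners are Young diagrams, as in [Ku, Shl], and have Vershik's limit shape [Ve].

The restriction to the lattice is part of our model: off the lattice exact contacts have measure zero, so the sticky attraction has no effect on a Gibbs measure. We do not treat temperatures near the critical one. For $\beta>(\log N)^2$ we obtain the Gaussian limit for the six sides, which determine $\Delta^W$, but not for the corners.

## 2 Analysis of Gibbs states

In this section $\beta_0\le\beta\le(\log N)^2$, although the statements about $W$ alone hold for all $\beta\ge\beta_0$. We take $\beta_0$ and $N$ large. Constants $c,C>0$ depend only on $\kappa$. We put
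$$x=e^{-\beta},\qquad \varepsilon=e^{-c\beta},\qquad \lambda=1/R,\qquad \Lambda=(\log N)^5,$$
and write $\tilde O(\cdot)$ for bounds that hold up to a power of $\log N$.

For $j\in\mathbb Z_6$ let $u_j=n(j\pi/3)$. Let $\mathbb H$ be the centred regular hexagon of area $R^2|W|$ whose $j$-th side has direction $u_j$. Denote its side length by $L$ and its outer normals by $n_j$. Oriented honeycomb edges have the directions $a_j=(u_j+u_{j+1})/\sqrt3$.

Near the corner between sides $j$ and $j+1$ we use the *coordinates of sector $j$*,
$$s=z\cdot a_j,\qquad y=z\cdot u_{j-1}.$$
The lattice lines $s=\text{const}$ are called *rows*. They are $\omega$ apart and bisect the edges of direction $\pm a_j$. The strips between consecutive rows are *slabs*. Every other edge lies in the middle of a slab and changes $y$ by $\pm\frac12$. Contours are oriented with the occupied sites on their left, and $|\gamma|$ is the number of edges of $\gamma$.

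We use two classical results. By [Har, HR], every $n$-point set $S\subset\mathcal L$ satisfies
$$\#\partial S\ge2\lceil\sqrt{12n-3}\rceil, \tag{3}$$
and the bound is attained. The second is the theorem of [KP]. Suppose polymer weights satisfy $\sum_{\gamma'\not\sim\gamma}|\zeta(\gamma')|e^{a(\gamma')+b(\gamma')}\le a(\gamma)$ for functions $a,b\ge0$, where $\not\sim$ denotes incompatibility. Then the logarithm of the partition function is a convergent sum of analytic cluster terms $\Phi(\mathfrak c)$, and $\sum_{\mathfrak c\not\sim\gamma}|\Phi(\mathfrak c)|e^{b(\mathfrak c)}\le a(\gamma)$.

We begin by summing over the vapour and the vacancies. Call a contour *small* if it is contractible and has diameter at most $K=\delta_0L$, and *large* otherwise. Here $\delta_0$ is a small constant.

**Lemma 2.1.** *Let $|\mathrm{Re}\,h|\le10\beta/L$. Let $\gamma$ be a contractible large contour enclosing the dense phase $D$. The sum of $x^{\#\partial S}e^{h(\#S-N)}$ over all $S\subset\mathbb T$ whose only large contour is $\gamma$ equals*
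$$x^{|\gamma|}\exp\Big(\sum_{e\in\gamma}\sum_{r\ge6}\varphi_r(e,\gamma;h)+f(h)M^2-hN+\alpha(h)|D|\Big),\qquad \alpha(h)=\frac{h+f(-h)-f(h)}\omega .$$
*The functions $f$ and $\varphi_r$ are analytic and $2\pi i$-periodic in $h$, and $f=x^6e^h+O(x^8)$ together with two derivatives. The term $\varphi_r$ depends only on the oriented edges of $\gamma$ within distance $r$ of the midpoint of $e$, and*
$$|\varphi_r|+|\partial_h\varphi_r|\le Cx^3e^{-\beta r/4}.$$
*For any family of large contours of total length $b$, the formula holds with $b$ in place of $|\gamma|$ and $O(b)$ in place of the double sum.*

**Proof.** Let $\gamma'$ be a small contour enclosing $A(\gamma')$ sites. Let $\Xi_h(\gamma')$ be the partition function of the contours strictly inside it, at fugacity $e^h$ and with the empty phase along $\gamma'$. Exchange particles and holes inside external contours and iterate, as in Pirogov–Sinai theory. A region in the dilute phase then becomes a gas of disjoint small contours with weights
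$$\zeta_h(\gamma')=x^{|\gamma'|}e^{hA(\gamma')}\,\Xi_{-h}(\gamma')/\Xi_h(\gamma').$$
In the dense phase $h$ is replaced by $-h$, and there is a factor $e^h$ per site.

We show by induction on $A$ that $\Xi_h(\gamma')\ne0$ and $|\partial_h\log\Xi_h(\gamma')|\le A(\gamma')/2$ for $|\mathrm{Re}\,h|\le c_*\beta/\operatorname{diam}\gamma'$, where $c_*$ is small. For imaginary $h$ we have $\Xi_{-h}=\overline{\Xi_h}$, so $|\zeta_h|=x^{|\gamma'|}$. For any contour satisfying the claim it follows that
$$|\partial_h\log\zeta_h|\le2A,\qquad |\zeta_h|\le x^{|\gamma'|}e^{2|\mathrm{Re}\,h|A}\le x^{0.95|\gamma'|},$$
because $A\le C|\gamma'|\operatorname{diam}\gamma'$. The expansion of the next $\log\Xi_h$ therefore converges, and termwise differentiation closes the induction.

Take $\delta_0\le c_*/20$. The *support* of a cluster is the union of the closed cells enclosed by its contours. By [KP] and Cauchy's estimate on discs of radius $c_*\beta/2r$, the clusters of total length $r$ whose support contains a given cell contribute at most $Cx^{0.8r}$. The same holds for their first two derivatives. Single cells have $r=6$ and weight $x^6e^h$, and all other clusters have $r\ge10$.

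Let $f(h)$ be the sum of $\Phi_h(\mathfrak c)$, divided by the number of cells in the support, over the clusters whose support contains a given cell. Subtracting the volume terms leaves
$$-\vartheta\,\Phi_h(\mathfrak c)-(1-\vartheta)\Phi_{-h}(\mathfrak c)$$
for each cluster whose support meets a large contour, where $\vartheta$ is the fraction of the support in the dilute phase. Share this term equally among the edges of $\gamma$ in the support, and let $\varphi_r$ collect the clusters of length $r$. □

Up to exponentially small errors $f'(0)=\rho$. So by (1) the function $B(h)=f(h)M^2-hN+\alpha(h)R^2|W|$ satisfies
$$B(h)=B(0)+O(\beta^2),\qquad B'(h)=O(\beta L)\qquad\text{for }|h|\le10\beta/L. \tag{4}$$

At $h=0$ and without the cutoff $K$, the terms $\varphi_r$ are defined for any self-avoiding path $\gamma$. The Wulff shape $W$ is the closure of the set of $w\in\mathbb R^2$ for which
$$\sum_\gamma x^{|\gamma|}\exp\Big(\sum_{e,r}\varphi_r(e,\gamma;0)+w\wedge v(\gamma)\Big)<\infty. \tag{5}$$
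The sum runs over paths from a fixed vertex, $v(\gamma)$ is the displacement, and $\wedge$ is the determinant. This is the usual definition through the decay rate of interface weights. The set $W$ is convex and has the symmetries of the lattice.

Now put
$$\psi_r=\exp(\varphi_r+2e^{-\beta r/5})-1,\qquad \tilde x=x\exp\Big(-2\sum_{r\ge6}e^{-\beta r/5}\Big),$$
so that $x^{|\gamma|}e^{\sum\varphi_r}=\tilde x^{|\gamma|}\prod_{e,r}(1+\psi_r)$. Expanding the product gives a sum over *marked* contours $\Gamma$. A mark is a pair $(e,r)$, and we regard the ball of radius $r$ about the midpoint of $e$ as part of $\Gamma$. Set
$$w_h(\Gamma)=\tilde x^{|\gamma|}\prod_{\rm marks}\psi_r,\qquad U_h(\Gamma)=w_h(\Gamma)\,e^{f(h)M^2-hN+\alpha(h)|D|},\qquad Z(\Gamma)=\frac1{2\pi}\int_{-\pi}^\pi U_{h+it}(\Gamma)\,dt .$$
The last integral does not depend on $h$. Its sum over all markings is the canonical weight $Z(\gamma)\ge0$ of the contour. The individual terms $Z(\Gamma)$ may be negative, so we always discard them in absolute value.

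For real $h$ we have $e^{-\beta r/5}\le\psi_r\le4e^{-\beta r/5}$. For $|t|\le\pi$, Lemma 2.1 gives
$$|w_{h+it}|\le w_h\,e^{Cx^3|t||\gamma|},\qquad \mathrm{Re}f(h+it)\le f(h)-cx^6t^2 . \tag{6}$$
Apply the second bound to $f(h)$ outside $D$ and to $f(-h)$ inside $D$. It follows that for every real $h$ in the strip
$$|Z(\Gamma)|\le e^{|\gamma|}U_h(\Gamma),\qquad\text{and}\qquad |Z(\Gamma)|\le CU_h(\Gamma)\ \text{ if }|\gamma|\le13L. \tag{7}$$

We next decompose marked paths. Let $\mathcal C_j$ be the closed cone of directions within $45^\circ$ of $a_j$. Suppose some edges of a marked path are declared *irregular*, including all those whose direction is not $a_{j-1}$, $a_j$ or $a_{j+1}$. The *defect* of a set of edges is the number of its irregular edges plus the sum of the radii of its marks. An edge is *calm* if for every $m\ge1$ the edges at most $m$ steps away have defect at most $c_0m$. Here $c_0$ is a small constant.

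**Lemma 2.2.** *The number of edges that are not calm is at most $C$ times the total defect. Let $z$ be the midpoint of an edge of direction $a_j$ which is calm or adjacent to a calm edge. Then the marked path after $z$ lies in $z+\mathcal C_j$, and the marked path before $z$ lies in $z-\mathcal C_j$.*

**Proof.** The first claim is Vitali's covering lemma. A stretch without defects consists of double steps $u_j$ and $u_{j+1}$, and stays within $41^\circ$ of $a_j$ as seen from $z$. This settles the first $1/c_0-1$ steps. After a larger number $m$ of steps, $s$ has grown by at least $\omega m/2-Cc_0m$ and $y$ has changed by at most $m/4+Cc_0m$. The marks there have radius at most $Cc_0m$. □

A *$j$-arc* is a marked self-avoiding path from the midpoint $z$ of an edge of direction $a_j$ to another such midpoint $z'$, which is contained in $(z+\mathcal C_j)\cap(z'-\mathcal C_j)$. Concatenations of $j$-arcs are $j$-arcs, and their weights $w_h$ multiply. Every arc splits uniquely into indecomposable arcs, which we call *pieces*. The *size* of a piece is its number of edges plus the sum of the radii of its marks.

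**Lemma 2.3.** *(i) There is an even analytic function $F$ on $\{|\mathrm{Re}\,p|<3\beta/2,\ |\mathrm{Im}\,p|<1\}$ with*
$$\omega F(p)=\log\big(2x^2\cosh(p/2)\big)+O(\varepsilon)$$
*such that in each sector $\partial W$ contains the graph $y=-F(s)$, $|s|\le4\beta/3$.*

*(ii) Put $Y(s)=-RF(\lambda s)$, $\xi=y-Y(s)$ and*
$$\bar w_h=w_h\exp\Big(\lambda\int(Y\,ds-s\,dy)\Big).$$
*Let $s^0<s^1$ be rows with $|s^i|\le5\beta R/4$, and let $|h|\le10\beta/L$. Let $q$ be constant on each slab, with $|\mathrm{Im}\,q|\le\frac12$ and $\|q\|:=\sup|q|+\operatorname{Var}q\le\beta/20$. With $p=-\lambda s$, the sum over all arcs from a given point of row $s^0$ to row $s^1$ satisfies*
$$\sum\bar w_h\,e^{\int q\,d\xi}=\exp\Big(\int_{s^0}^{s^1}\big[F(p+q)-F(p)-qF'(p)\big]ds+\Theta\Big),\qquad\Theta=O(\beta). \tag{8}$$
*Let $h_0>0$ solve $\alpha(h_0)=\lambda$. Passing from $(q,h)$ to $(0,h_0)$ and moving the end rows by a distance $l$ changes $\Theta$ by $O\big(\beta(\|q\|+R|h-h_0|+\lambda l)\big)$.*

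**Proof.** Give the $i$-th slab a tilt $p_i$ in the domain of (i), and multiply all weights by $e^{\int p\,dy}$. The only pieces that cross a single slab are the two unmarked steps $u_j,u_{j+1}$. Their total weight is $m_i=2\tilde x^2\cosh(p_i/2)$.

Consider a piece with $n$ edges that crosses $l\ge2$ slabs. Let $b$ be the number of its edges whose direction is not $a_{j-1},a_j,a_{j+1}$. Edges alternate between the classes $\{a_j,a_{j\pm2}\}$ and $\{a_{j\pm1},a_{j+3}\}$. Each of the $b$ edges advances by $\omega$ less than the other edges of its class, so $n=2l+2b$.

Every edge has tilted weight at most $e^{-\beta/4}$. Division by $\prod m_i$ cancels $l$ edges of direction $a_j$ and one slanted edge in each slab. The remaining edges contribute at most $C^ne^{-\beta b/2}$. No inner edge of direction $a_j$ is calm, so by Lemma 2.2 the defect is at least $cn$. Since there are at most $2^n$ paths, the pieces crossing $l\ge2$ given slabs satisfy
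$$\sum\big|w_h\,e^{\int p\,dy}\big|\,e^{\rm size}\le\varepsilon^l\prod|m_i| . \tag{9}$$
The same bound holds for $\partial_hw_h$.

Regard these pieces as polymers on the line of slabs. By [KP], the logarithm of the total tilted weight of the arcs between two rows is
$$\sum_i\log m_i+\sum_I\Psi_I(p,h),\qquad|\Psi_I|+|\partial_h\Psi_I|\le\varepsilon^{|I|}. \tag{10}$$
Here $I$ runs over intervals of slabs. The term $\Psi_I$ is translation invariant and depends analytically on $(p_i)_{i\in I}$ and $h$.

For a constant tilt, $h=0$ and no cutoff, define $\omega F(p)$ as $\log m_i$ plus the sum of $\Psi_I$ over the intervals that start at $i$. The arcs crossing $l$ slabs then have total weight $e^{\omega lF(p)+O(1)}$. By (9) and the renewal equation,
$$\sum_{\rm pieces}w_0\,e^{p\Delta y-F(p)\Delta s}=1\qquad\text{for real }p. \tag{11}$$

If $w$ has sector coordinates $(s_w,y_w)$, then $w\wedge v=y_w\Delta s-s_w\Delta y$. So the contribution of arcs to (5) is finite exactly when $y_w<-F(s_w)$. A general marked path consists of an arc and two end parts, or of one such part alone, where these parts contain no inner calm edge of direction $a_j$. If $|y_w+F(s_w)|\le1$, the count above bounds the tilted weight of their edges by $e^{C\beta}C^ne^{-\beta b/2}$. Their defect is at least $cn-C$, so their total weight is finite. This proves (i).

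For (ii), note that $\int s\,dy$ only involves the values of $s$ in the middle of the slabs. So (10) applies with $p_i=-\lambda s_i+q_i$. Replace each $\Psi_I(p,h)$ by its value at $h=0$ and at the constant tilt $p_{\min I}$. By Cauchy's estimate the total error is $O(1+\operatorname{Var}p+L|h|)=O(\beta)$. The cutoff affects only intervals with $|I|\ge cK$. This gives (8).

Moving an end by one row changes the error by $O(\lambda)$. The dependence on $q$ and $h$ follows from Cauchy's estimate for $\Theta$ itself. □

By (i), $W$ is within bounded distance of a regular hexagon of side $2\beta/\omega$. Hence
$$R=\frac{\omega L}{2\beta}\big(1+O(1/\beta)\big),\qquad 2R|W|=12\beta L+O(L).$$
On $|p|\le4\beta/3$ we have
$$0\le F''\le C,\qquad F''\ge c\text{ on }[-1,1],\qquad\int F''=\tfrac2{\sqrt3}+O(\varepsilon),\qquad\int p^2F''\le C. \tag{12}$$
Within distance $L/10$ of the midpoint of side $j$ of $\mathbb H$, the normal of $R\partial W$ is $n_j+O(\varepsilon)$.

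Put $Z_*=e^{B(0)-2R|W|}$. Call a class of configurations, or of marked contours, *negligible* if the sum of its absolute weights is at most $e^{-\Lambda/2}Z_*$. We will see that the partition function is at least $e^{-o(\Lambda)}Z_*$.

**Lemma 2.4.** *Let $\delta_1>0$ and let $\beta_0$ be large. Outside a negligible class there is exactly one large contour, it encloses the dense phase, and after a translation it has the following properties.*

*(i) It has $(12+O(\delta_1))L$ edges. With a suitable starting point, its $k$-th edge is within $\delta_1L$ of the point at arclength $k/2$ on $\partial\mathbb H$.*

*(ii) With at most $\delta_1L$ exceptions, the edges assigned in this way to side $j$ have direction $a_{j-1}$ or $a_j$.*

*(iii) The radii of its marks sum to at most $\delta_1L$.*

**Proof.** Suppose the large contours have total length $b$ and the dense phase has $A$ cells. There are at most $C^b$ such families, since each contour has at least $K$ edges. Use Lemma 2.1 and (4) with $h=\pm6\beta/L$, and (7) for marked contours. The total absolute weight is then at most
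$$\exp\Big(B(0)+C\beta^2-(\beta-C)b-\frac{5\beta}L|A-3L^2|\Big).$$

Let $\delta_2$ be small. The values $b>(12+\delta_2)L$ are negligible. For smaller $b$ all contours are contractible, since $M\ge17L$. The case of a dense phase outside the contours is negligible, because then $A\ge M^2-4L^2$. Otherwise (3) gives $b\ge12L-4(3L^2-A)_+/L-1$. So we may assume $|A-3L^2|\le\delta_2L^2$, and the total absolute weight is at most $e^{CL}Z_*$. Marks of total radius above $\delta_2L$ cost a further factor $e^{CL-\beta\delta_2L/10}$, which proves (iii).

A contour of length $b_i$ encloses at most $(b_i^2+12)/48$ cells. Hence the longest one has length at least $(12-C\delta_2)L$. The others have total length at most $C\delta_2L<K$, so they do not exist.

Finally, join every second vertex of the contour, rescale by $L$, and let $\delta_2\to0$. Any limit curve has length at most $6$ in the norm with unit ball $\operatorname{conv}\{u_j\}$. Its convex hull has at least the area of the regular hexagon of side $1$. That hexagon is the unique isoperimetric set for this norm [FM]. So the curve passes through its six corners and traverses its boundary once, counterclockwise and at unit speed. As $u_j$ is an extreme point of the unit ball, the proportion of double steps $u_j$ along side $j$ tends to one. This gives (i) and (ii) for small $\delta_2$. □

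Fix a small $\delta$ and take $\delta_1\ll\delta$. Let $z$ be the midpoint of an edge of direction $a_{j-1}$ which is followed by an edge of direction $a_j$, with midpoint $z^+$. Call $z$ a *$j$-junction* if the $L/10$ edges before $z$ lie in $z-\mathcal C_{j-1}$ and the $L/10$ edges after $z^+$ lie in $z^++\mathcal C_j$, marks included.

A *frame* of $\Gamma$ is a choice of $j$-junctions $z_j$ with two properties: the part $\Gamma_j$ from $z_j^+$ to $z_{j+1}$ is a $j$-arc, and the $z_j$ are within $\delta L$ of the midpoints of the sides of some translate of $\mathbb H$. Any six arcs with such endpoints form a framed contour, because the six regions confining them are disjoint.

For a contour as in Lemma 2.4, any six junctions within $\delta L/2$ of the midpoints form a frame. Indeed, beyond $L/10$ steps the cone conditions follow from (i) and (iii). Such junctions exist by (ii), (iii) and Lemma 2.2.

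Let the origin be within $C\delta L$ of the centre of a frame. Let $d_j$ be the signed distance of $z_j$ from $R\partial W$ in the direction $n_j$.

**Lemma 2.5.** *For $|h|\le10\beta/L$ and $\nu=\alpha(h)-\lambda$,*
$$U_h(\Gamma)=Z_*\prod_j\bar w_h(\Gamma_j)\,\exp\Big((1+O(\eta))\frac{\lambda|d|^2}{\sqrt3}+\nu\sum_j\int_{\Gamma_j}\xi\,ds+O(|\nu||d|^2)+\Theta'\Big), \tag{13}$$
*with $\eta=\varepsilon$ and $\Theta'=O(\beta^2)$. Suppose in addition that each $z_j$ is within $\tilde O(\sqrt R)$ of the point where the ray in direction $n_j$ meets $R\partial W$, and that $h-h_0=\tilde O(R^{-3/2})$. Then $\eta=\tilde O(R^{-1/2})$, and $\Theta'$ is constant up to $\tilde O(R^{-1/2})$.*

**Proof.** In sector $j$ let $H_j=\frac12sy-\int_0^sY$, so that $dH_j=\xi\,ds-\frac12z\wedge dz$. Put $\mathcal J=\sum_j(H_{j-1}-H_j)(z_j)$. Apart from the short connections from $z_j$ to $z_j^+$, integration along the contour gives
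$$|D|=\sum_j\int_{\Gamma_j}\xi\,ds-\mathcal J=\sum_j\int_{\Gamma_j}(Y\,ds-s\,dy)+\mathcal J .$$
The connections contribute $O(L)$, and this contribution varies at most linearly with the $z_j$.

The differential of $H_{j-1}-H_j$ is $(\xi\,ds)_{j-1}-(\xi\,ds)_j$, which vanishes on $R\partial W$. If all $z_j$ lie on this curve, the first identity applied to $RW$ gives $\mathcal J=-R^2|W|$.

Now move $z_j$ in the direction $n_j$. The two $s$-coordinates change at rates $\frac12$ and $-\frac12$. Both values of $\xi$ equal $(1+O(\eta))d_j/\omega$, where $\eta$ bounds the deviation of the normal of $R\partial W$ from $n_j$ nearby. Hence
$$\mathcal J=-R^2|W|+(1+O(\eta))|d|^2/\sqrt3 .$$
Write $U_h=w_h\exp\big(B(h)+(\lambda+\nu)(|D|-R^2|W|)\big)$. Use the second expression for $|D|$ in the term with $\lambda$ and the first in the term with $\nu$. Then apply (4). □

On an arc we define $\xi$ at a row by adding to its initial value the increments in the preceding slabs. It differs from the actual value at a crossing by at most the size of the piece there.

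**Lemma 2.6.** *Let $c_1>0$ and let $\beta_0$ be large. Outside a negligible class, every frame of $\Gamma$ has the following properties, when the origin is chosen to minimize $|d|$.*

*(i) $|d|^2\le4R\Lambda$.*

*(ii) All pieces have size at most $\Lambda^2$.*

*(iii) For rows $s<s'$ of one arc, $|\xi(s')-\xi(s)|\le\Lambda^2(V+R^{0.9})^{1/2}$, where $V=\int_s^{s'}F''(\lambda\,\cdot)$.*

*(iv) Within $L/10$ of the midpoint of side $j$, declare all edges irregular whose direction is not $a_{j-1}$ or $a_j$. Then any $n\ge\Lambda^2$ consecutive pieces starting there have defect at most $c_1n$.*

**Proof.** By Lemma 2.4 and (7) it suffices to estimate $\sum U_h$ for a real $h$ of our choice. We may fix the $z_j$, since they have only polynomially many positions.

For (i), choose $h$ and $\mu_j$ by
$$\nu=-\frac{\lambda}{3\sqrt3\,L}\sum_jd_j,\qquad\mu_j=\lambda(d_{j+1}-d_j).$$
We have $\int\xi\,ds=[s\xi]-\int s\,d\xi$, and the ends of each arc are at $s=\pm\omega L/2+O(\delta L)$. Therefore
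$$\sum_j[s\xi]=L\sum_jd_j+O(\delta L|d|+L).$$
Insert the factor $1=\exp\mu_j(\int d\xi-[\xi])$ for each arc, release its endpoint, and apply (8) with $q=\mu_j-\nu s$. Write the bracket in (8) in Taylor's integral form and use the argument of $F''$ as the variable of integration. By (12) the integral is at most
$$(1+C\delta)\frac{R\mu_j^2}{\sqrt3}+CR\Big(\frac{|\mu_j\nu|}\lambda+\frac{\nu^2}{\lambda^2}\Big).$$
The second term is $O(\lambda|d|^2/\beta)$. So (13) gives
$$\log\frac{\sum U_h}{Z_*}\le\frac\lambda{\sqrt3}\Big(|d|^2-\sum_j(d_{j+1}-d_j)^2-\frac13\Big(\sum_jd_j\Big)^2+C\delta|d|^2\Big)+C\beta^2 .$$

Without the error term, the quadratic form has eigenvalues $-1,0,0,-2,-2,-3$. Its kernel consists of the translations $d_j=z\cdot n_j$. By the choice of the origin, the component of $d$ in the kernel is $O(\varepsilon|d|)$. The right hand side is thus at most $-|d|^2/2R+C\beta^2$, which proves (i).

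Given (i), take $h=h_0$. By (13) and (8) it suffices to show that, for a single arc with free endpoint, each remaining property fails with total weight $\bar w_{h_0}$ at most $e^{-c\Lambda^2}$.

For (ii), apply (9) to the large piece and (8) to the two arcs beside it.

For (iii), use Chebyshev's inequality and (8) with $q=\pm(V+R^{0.9})^{-1/2}1_{[s,s']}$. The integral in (8) is then at most $q^2(V+CR|q|)\le C$.

In the region of (iv) the tilt has modulus at least $3\beta/4$, so the irregular one of the two elementary steps has weight $O(\varepsilon)$. By (9), the pieces starting at a given point satisfy $\sum\bar w_{h_0}e^{\rm defect}\le1+C\varepsilon$. Chebyshev's inequality gives the bound $e^{C\beta-(c_1-C\varepsilon)n}$. □

Call $\Gamma$ *good* if it satisfies Lemmas 2.4 and 2.6, with $c_1\ll c_0$. A good contour is within Hausdorff distance $\Lambda^3\sqrt R$ of a translate of $R\partial W$.

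Moreover, near the midpoint of side $j$ any $\Lambda^2$ consecutive edges contain a $j$-junction. Indeed, by (iv) the condition for calmness holds at all scales between $\Lambda^2$ and $L/10$. By Vitali's lemma it fails at a smaller scale only for a fraction $Cc_1/c_0$ of these edges. The proof of Lemma 2.2 then applies on both sides.

We now place the contour in the plane, in a way that does not refer to the marks. Let $\pm s_*$ be the $s$-coordinates at which $R\partial W$ meets the two symmetry axes $n_j,n_{j+1}$ in sector $j$. Let $\ell_j$ be the row of sector $j-1$ closest to $s_*$. Let $k_j$ be the value of $y-Y(s)$ at the outermost point of $\gamma\cap\ell_j$.

A *placement* of $\gamma$ is a lattice translate which is within Hausdorff distance $R^{0.6}$ of $R\partial W$ and satisfies $|k_0|,|k_1|\le\Lambda^5\sqrt R$. If a good contour is close to $z+R\partial W$ and $|z|\le CR^{0.6}$, then $k_j=z\cdot n_j/\omega+O(\Lambda^3\sqrt R)$. So all good contours have the same number of placements up to a factor $1+o(1)$. Let $\mathbb P'$ be the probability measure on placed contours proportional to $Z(\gamma)$.

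For each $\theta$ choose a sector and a row $s(\theta)$ with $|s(\theta)|\le s_*-R^{0.7}$, at which the normal of $R\partial W$ is within $CR^{-0.3}$ of $n(\theta)$. Let $\phi$ be the angle between this normal and the $y$-axis. Put
$$\tilde X(\theta)=R^{-1/2}\,\xi(s(\theta))\cos\phi .$$
Here $\xi+Y$ is the signed sum of the heights at which $\gamma$ crosses the half-row $y>0$. This is a function of $\gamma$ alone, and for good contours it agrees with the previous definition of $\xi$.

**Proposition 2.7.** *The partition function is at least $N^{-C}e^{-C\beta^2}Z_*$. Let $g$ be a signed measure on the circle, of total variation $\tilde O(1)$, which annihilates $\cos\theta$ and $\sin\theta$. Then*
$$\mathbb E'\,e^{i\int\tilde X\,dg}=\mathbb E\,e^{i\int G_\beta\,dg}+O(R^{-1/10}).$$

**Proof.** *Step 1: a unique frame.* For a good placed contour let $z_j$ be the first $j$-junction near the midpoint of side $j$ that lies on or beyond $\ell_j$. It lies on one of the first $n=\lceil\Lambda^3\rceil$ such rows. Let the *tail* $T_j$ consist of the last $n$ pieces of $\Gamma_{j-1}$.

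The tail starts before $\ell_j$. Whether one of its points is a junction can be read off from the tail alone, since the earlier part of $\Gamma_{j-1}$ and the arc $\Gamma_j$ lie in their cones. The tail also determines $k_j$, because $\Gamma_j$ can return to $\ell_j$ only further inside.

Call a tail *admissible* if its pieces have size at most $\Lambda^2$, it ends on one of these $n$ rows, and it contains no earlier junction on or beyond $\ell_j$. Sliding a tail along $\ell_j$ changes $k_j$ by integers. It preserves admissibility and the weight $\bar w_h$. We use $T=(T_j)$ for the tails up to sliding.

Consider all data $(T,k)$ with admissible tails, $|k_0|,|k_1|\le\Lambda^5\sqrt R$, and $|k_j|\le\Lambda^6\sqrt R$ for the other $j$. Complete them by six arbitrary arcs from $z_j^+$ to the start of $T_{j+1}$. Every good placed contour arises exactly once, and every good contour that arises is a placement. The other contours that arise are negligible, up to a factor $N^C$. It therefore suffices to compute $\sum Z(\Gamma)e^{i\int\tilde Xdg}$ for fixed $(T,k)$, with $\xi$ defined along the arcs. Note that $d_j=\omega k_j+\tilde O(1)$.

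*Step 2: Fourier inversion.* For fixed data, $|D|$ equals a constant of order $L^2$ minus $\sum_j\int s\,dy$ over the six free arcs. Enforce the endpoint of each free arc by integrating $\exp\mu_j(\int dy-\text{its prescribed value})$ over $\mathrm{Im}\,\mu_j\in[-\pi,\pi]$. Together with $t=\mathrm{Im}\,h$ this gives a sevenfold integral. The arcs are now independent, with tilts
$$p_i=-\alpha(h)s_i+\mu_j+i\,\tilde O(R^{-1/2}),$$
where the last term comes from $g$. The real parts $\mathrm{Re}\,\mu_j=\tilde O(R^{-1/2})$ and $\mathrm{Re}\,h=h_0+\tilde O(R^{-3/2})$ will be chosen in Step 3. Let $I_0$ be the value of the integrand at these real parameters and $g=0$.

To bound the integrand, sum over the two elementary steps in each slab and then take absolute values. In the slabs with $|s_i|\le R$, the factor $|m_i|$ is at most its value at the real tilt times $1-c\sin^2(\mathrm{Im}\,p_i/2)$. By (10), the sum over arcs gains the same kind of factor.

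There are two losses. By (6) the weights increase by at most $e^{Cx^3|t|}$ per edge. Also $|\mathrm{Re}\,\alpha(h)-\alpha(\mathrm{Re}\,h)|\le Cx^6|t|\beta/L$, because $\alpha$ is imaginary on the imaginary axis. By (9) and (10), these losses amount to at most $e^{Cx^3|t|L}$. The factor $e^{f(h)M^2}$ gains $e^{-cx^6t^2M^2}$, and the product of the two is bounded.

Since $\omega\,\mathrm{Im}\,\alpha(h)=t(1+O(x^6))$, summing the squared sines bounds the integrand by
$$I_0\exp\Big(\tilde O(1)-cR\sum_j\min\{1,(\mathrm{Im}\,\mu_j)^2+R^2t^2\}\Big).$$
So with an error $e^{-\Lambda}I_0$ we may restrict to $\mu_j=\tilde O(R^{-1/2})$ and $\nu=\tilde O(R^{-3/2})$.

*Step 3: the Gaussian integral.* Let $\xi_j(s)$, $|s|\le s_*$, be independent Gaussian processes that start at $d_j/\omega$ and have independent centred increments of variance $F''(\lambda s)\,ds=R\,|d\tan\phi|$. At the point with normal $n(\theta)$ put $X(\theta)=R^{-1/2}\xi_j\cos\phi$. Let $\mathfrak p(d)$ be the joint density of the variables
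$$\xi_j(s_*)-d_{j+1}/\omega\quad(j\in\mathbb Z_6),\qquad \sum_j\int\xi_j\,ds \tag{14}$$
at zero. Divide the first six by $R^{1/2}$ and the last by $R^{3/2}$. By (12), their means, their covariance matrix and its inverse are then $\tilde O(1)$. Choose $\mathrm{Re}\,\mu_j$ and $\mathrm{Re}\,\nu$ as the exponential tilt that centres (14). These values have the sizes required in Step 2.

In the remaining region the perturbation in (8) has $\|q\|=\tilde O(R^{-1/2})$. The integral in (8) therefore equals $\frac12\int q^2F''\,ds+\tilde O(R^{-1/2})$. The terms $\Theta$ and $\Theta'$ depend only on $T$, up to errors of the same order. This is also the order of the errors from moving the ends of the arcs to $\pm s_*$ and from linearizing $\nu$ in $h$.

By (13), the integrand is thus $1+\tilde O(R^{-1/2})$ times the corresponding Gaussian transform. Integrating, we find that the data $(T,k)$ contribute
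$$c(T)\,e^{\lambda|d|^2/\sqrt3}\,\mathfrak p(d)\,\Big(\mathbb E\big[e^{i\int X\,dg}\,\big|\,(14)=0\big]+O(R^{-1/10})\Big), \tag{15}$$
$$c(T)=Z_*\,e^{O(\beta^2)}\prod_j\bar w_{h_0}(T_j)>0 .$$
The error term also covers the replacement of the normal at $s(\theta)$ by $n(\theta)$.

*Step 4: summation.* The measure $e^{\lambda|d|^2/\sqrt3}\mathfrak p(d)\,dd$, combined with the conditioned processes, is Gaussian. We identify it by its Cameron–Martin form. Let $\sigma=\tau+\tau''$ be the length measure of $\partial W$ in terms of the normal angle. Then $\sum_j\int\xi_j\,ds=R^{3/2}\int X\,d\sigma$. In each sector,
$$\int\frac{(d\xi_j)^2}{R\,d\tan\phi}=\int(X'^2-X^2)\,d\phi+\big[X^2\tan\phi\big]_{-\pi/6}^{\pi/6}.$$
One half of the sum of the boundary terms is $\lambda|d|^2/\sqrt3$, which cancels the prefactor exactly. So the measure has formal density $e^{-J(X)/2}$ on the hyperplane $\int X\,d\sigma=0$, where
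$$J(X)=\int_0^{2\pi}(X'^2-X^2)\,d\theta .$$

The form and the hyperplane are invariant under adding first harmonics, that is, under translations. We have $J(X,\tau)=-\int X\,d\sigma$ and $J(\tau)=-2|W|$. Write $X=X_0+b\tau$ with $X_0$ of mean zero. On the hyperplane,
$$J(X)=J(X_0)+2|W|b^2 .$$
Since $\|\tau\|_{H^1}^2\le C|W|$, the form $J$ is coercive there modulo first harmonics, uniformly in $\beta$.

The last two terms of (2) are the Green function $\mathcal G$ of $-\partial_\theta^2-1$ on the complement of the first harmonics, and $\mathcal G\sigma=-\tau$. On the hyperplane, $2\int X\,dg-J(X)$ is therefore maximal at $X=\mathcal Gg+\tau\int\tau\,dg/(2|W|)$. Hence, for each fixed $(d_0,d_1)$, the variable $\int X\,dg$ has the law of $\int G_\beta\,dg$.

For fixed $T,k_0,k_1$, the sum of (15) over $k_2,\dots,k_5$ is a Riemann sum for this Gaussian integral, with relative error $\tilde O(R^{-1/2})$. By coercivity the range of summation contains all but a superpolynomially small part of the mass.

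It remains to bound $\sum_Tc(T)$ from below. A tail that ends on $\ell_j$ itself contains no earlier junction on or beyond $\ell_j$. By (11) and (9), the pieces of size at most $\Lambda^2$ ending at a given point have total weight $\bar w_{h_0}$ equal to $1+\tilde O(1/R)$. So $\sum_Tc(T)\ge e^{-C\beta^2}Z_*$. As $\beta^2=o(\Lambda)$, the main term dominates all negligible classes, and both assertions follow. □

We can now prove the Gaussian limit.

**Theorem 2.8.** *Let $\beta_0\le\beta\le(\log N)^2$. Translate $D$ so that its support function $\tau_D$ is orthogonal to $\cos\theta$ and $\sin\theta$, and put*
$$X_N=R^{-1/2}(\tau_D-R\tau).$$
*As $N\to\infty$, the bounded Lipschitz distance between the laws of $X_N$ and $G_\beta$ on $C(S^1)$ tends to zero, uniformly in $\beta$. With probability tending to one, $\partial D$ is within Hausdorff distance $o(\sqrt R)$ of the curve obtained by moving each point of $R\partial W$ with normal $n(\theta)$ by $\sqrt R\,X_N(\theta)\,n(\theta)$.*

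**Proof.** By Proposition 2.7, with probability tending to one the contour has a good marking. Such contours have asymptotically equal numbers of placements. So we may work under $\mathbb P'$.

For a good contour, Lemma 2.6 gives $\tilde X=\tilde O(1)$ and
$$|\tilde X(\theta)-\tilde X(\theta')|=\tilde O\big(|\theta-\theta'|^{1/2}+R^{-1/20}\big). \tag{16}$$
Here we use that changing the origin by $\tilde O(\sqrt R)$ adds a first harmonic to $\tilde X$, up to an error that (16) absorbs. By the same lemma, the contour is within $\tilde O(R^{9/20})$ of the curve with normal displacement $\sqrt R\,\tilde X$.

The curvature of $\partial W$ is bounded. So a point of $R\partial W$ with normal $n(\theta')$ lies at least $cR|\theta-\theta'|^2$ inside the tangent line with normal $n(\theta)$. Only angles with $|\theta-\theta'|=\tilde O(R^{-1/4})$ therefore matter for $\tau_D(\theta)$. Consequently $X_N$ equals $\tilde X$ minus its first harmonics, up to $\tilde O(R^{-1/20})$. This proves the last assertion. Proposition 2.7 now identifies the finite dimensional distributions.

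For tightness, let $V$ be the increment between $\theta$ and $\theta'$ of $\tilde X$ minus its first harmonics. The corresponding increment of $G_\beta$ has variance at most $C|\theta-\theta'|$. For $t=\tilde O(1)$, Proposition 2.7 gives
$$\mathbb E'(1-\cos tV)^2\le Ct^4|\theta-\theta'|^2+O(R^{-1/10}).$$
Averaging over $t\in[0,4/a]$ yields
$$\mathbb P'(|V|>a)\le C|\theta-\theta'|^2a^{-4}+O(R^{-1/10})\qquad\text{whenever }1/a=\tilde O(1).$$
Apply Kolmogorov's chaining argument on dyadic grids down to a mesh $\Lambda^{-C}$. Only $\tilde O(1)$ increments occur, so the error terms sum to $o(1)$. Below this mesh, (16) applies. The family $(G_\beta)$ is tight as well, and the theorem follows by passing to subsequences. □

## 3 Passage to zero temperature

We now let $(\log N)^2\le\beta\le\infty$ and take $L=\sqrt{N/3}$. All estimates are uniform in $\beta$, so the case $\beta=\infty$ follows by taking the limit at fixed $N$.

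A *lattice hexagon* is a set $H=\{z\in\mathcal L:z\cdot n_j\le\omega k_j\text{ for all }j\}$ with integers $k_j$. Its side lengths are $k_{j-1}+k_{j+1}-k_j$, and its perimeter is $P=\sum k_j$. Let $d$ be the projection of $(k_j)$ onto the three-dimensional space $\mathcal V$ orthogonal to the constants and to the translations $(z\cdot n_j)_j$. Pick's formula gives
$$\#\partial H=2P+6,\qquad\#H=\frac{(P+3)^2+3}{12}-Q(d),\qquad Q(d)=\frac12\sum_j\big((d_{j+1}-d_j)^2-d_j^2\big).$$
The form $Q$ is positive definite on $\mathcal V$. For fixed $P$, hexagons modulo translations correspond to points $d$ of a coset of a fixed lattice in $\mathcal V$.

A *truncated hexagon* is a lattice hexagon with a Young diagram removed at each corner, in such a way that its contour consists of six staircases and touches all six sides. The removal does not change the number of broken bonds. If $N$ sites remain, the diagrams have total size $m-Q(d)$, where
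$$m=\frac{(P+3)^2+3}{12}-N=\frac{(\#\partial S)^2+12}{48}-N .$$
By (3), ground states have $m=r(N)$.

The number $p_6(n)$ of sextuples of Young diagrams of total size $n$ is nondecreasing in $n$. By Meinardus' theorem [An, Chapter 6],
$$p_6(n)\sim c\,n^{-9/4}e^{2\pi\sqrt n}. \tag{17}$$
We put $p_6(n)=0$ for $n<0$.

**Proposition 3.1.** *Let $\beta\ge(\log N)^2$ and put $R'=\omega\sqrt m/\pi$.*

*(i) With probability tending to one, $S$ is a truncated hexagon and $m\le C(L+L^2/\beta^2)$. If $\beta\ge7N^{1/4}$, then with probability tending to one $S$ is a ground state.*

*(ii) If $m\to\infty$ in probability, then $\omega d/\sqrt{R'}$ converges in law to the Gaussian vector on $\mathcal V$ with density proportional to $e^{-Q/\omega}$.*

*(iii) With probability tending to one, either $m<L/10$, or each diagram has diameter at most $CR'\log N$ and its staircase is within $C\sqrt{R'\log N}$ of the curve*
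$$y=-\frac{R'}\omega\log\Big(2\cosh\frac{s}{2R'}\Big),$$
*in sector coordinates centred at the corner.*

*(iv) If $\beta=o(N^{1/4})$, then with probability tending to one*
$$|m-m_\beta|\le C\big(L+m_\beta^{3/4}\sqrt{\log N}\big),\qquad m_\beta=\frac{\pi^2N}{12\beta^2-\pi^2}.$$

**Proof.** Let $\mathcal H$ be the set of lattice hexagons, modulo translations, whose sides lie in $[L/2,2L]$. Consider the auxiliary ensemble of all $H\in\mathcal H$ together with six diagrams of total size $\#H-N$, where the diagrams may overlap. Give each the weight $x^{2P+6}$, so that the partition function is
$$\bar Z=\sum_{H\in\mathcal H}x^{2P+6}\,p_6(\#H-N).$$
We first prove the assertions for this ensemble.

By (17), the total weight of a given $P$ is
$$N^{O(1)}\exp\big(2\pi\sqrt m-\beta\sqrt{48(N+m)-12}\big). \tag{18}$$
For the lower bound, use a hexagon with bounded $Q(d)$. If $m$ itself is bounded, use the hexagon circumscribed about a ground state.

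If $P$ exceeds its least value by $t\ge1$, then $m\le r(N)+2tL$. The relative weight of this $P$ is at most $N^Ce^{-2\beta t+2\pi\sqrt{2tL}}$, which is at most $N^Ce^{-\beta t}$ once $t\ge8\pi^2L/\beta^2$. Since $r(N)\le L+1$ and $8\pi^2/\sqrt3<49$, we obtain the bound on $m$ and the statement on ground states in (i).

Under the hypothesis of (iv), this bound reads $m\le Cm_\beta$. In that range the exponent in (18) is maximal at $m_\beta+O(1)$. Its second derivative is at most $-cm_\beta^{-3/2}$, and is of this order near $m_\beta$. The possible values of $m$ are $O(L)$ apart. This gives (iv).

Given $P$, the law of $d$ is proportional to $p_6(m-Q(d))$. By (17), the ratio $p_6(m-Q)/p_6(m)$ is at most $Ce^{-cQ/\sqrt m}$, and it is asymptotic to $e^{-\pi Q/\sqrt m}$ when $Q=O(\sqrt m)$. This gives (ii).

For (iii), let each staircase take independent steps $\pm\frac12$ in the slabs $s_i\in\omega(\mathbb Z+\frac12)$, with probability $(1+e^{s_i/R'})^{-1}$ for an upward step. Call a step reversed if it differs from the corresponding step of the untruncated corner. Condition each staircase to have equally many reversed steps on both sides of the corner. It then bounds a diagram of size $\sum|s_i|/\omega$, summed over the reversed steps. Conditioning further on the total size $m'=m-Q(d)$ produces the uniform distribution.

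The conditioning event has probability
$$p_6(m')\,e^{-\pi m'/\sqrt m-\pi\sqrt m+O(1)},$$
which is at least $N^{-C}$ when $Q(d)\le\sqrt m\log N$. The latter holds with probability tending to one. Before conditioning, the mean staircase is the stated curve up to $O(1)$, and the total variance is $O(R')$. So Bernstein's inequality and a union bound prove (iii).

Since $R'\log N=o(L)$, with probability tending to one all diagrams have fewer than $L/10$ rows and columns. They then define a truncated hexagon. It remains to show that, in the Gibbs ensemble, configurations other than truncated hexagons with $H\in\mathcal H$ have weight $o(1)$ relative to $M^2\bar Z$ or to the partition function.

There are at most $N^{2b}$ configurations with $b$ broken bonds. Comparing with a ground state, we may assume $\#\partial S\le12L(1+C/\log N)$. All contours are then contractible.

A *pocket* is a segment of empty sites in a lattice line such that the two sites at its ends are occupied, and so are all its neighbours in one of the adjacent lines. Filling a pocket lowers $\#\partial S$ by at least $2$, as in [Sch, Lemma 2.2]. Fill pockets until none is left. The result $S'$ has $N(1+o(1))$ sites by (3), and at least $N$. The configurations that lead to $S'$ in $k$ steps have total weight at most $(N^2x^2)^k\,x^{\#\partial S'}$.

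Each component of $S'$ is a truncated hexagon. To see this, follow a contour and lift the index of its direction $a_j$ to $\mathbb Z$. The index changes by $\pm1$ at each vertex. A shortest stretch along which it falls by $3$ borders a pocket. So the index never falls by $3$. This excludes holes, and it means that only $a_{j-1},a_j,a_{j+1}$ occur while the running maximum of the index is $j+1$. These are the six staircases.

By (3), one component has $N(1+o(1))$ sites, and the sides of its hexagon $H$ are $L(1+o(1))$. The other components have $b'=o(L)$ broken bonds in total, and at most $b'^2$ sites. Given $H$ and $b'$, there are at most $CN\,p_6(\#H-N+b'^2)$ choices for the main component, up to translation.

If $b'=0$, the total weight of the terms with $k\ge1$ is at most $CN^3x^2M^2\bar Z$. If $b'\ge6$, push one side of $H$ outwards by $\lceil2b'^2/L\rceil\le1+b'/12$ rows. This is an injective map into $\mathcal H$. It adds at least $b'^2$ sites and at most $b'/2$ broken bonds. The total weight of these terms is therefore at most
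$$CN\sum_{b'\ge6}N^{2b'}x^{b'/2}M^2\bar Z .$$
Both bounds are $o(M^2\bar Z)$. So the two ensembles are asymptotically equal in total variation. □

We can now determine the deviation from the Wulff shape. Let $\hat\sigma$ be the measure $\sigma=\tau+\tau''$ normalized to mass one, and put
$$\mathcal D_\beta=\min_{z\in\mathbb R^2}\int|G_\beta(\theta)-z\cdot n(\theta)|\,\hat\sigma(d\theta).$$

**Theorem 3.2.** *Let $\beta_0\le\beta=o(N^{1/4})$. The bounded Lipschitz distance between the laws of*
$$\frac{\Delta^W}{\sqrt R\,\operatorname{Per}(RW)}\qquad\text{and}\qquad\mathcal D_\beta$$
*tends to zero. Moreover,*
$$\Delta^W\asymp N^{3/4}\beta^{-1/2},\qquad\Delta^{\rm hex}\asymp N\beta^{-2}+N^{3/4}\beta^{-1/2}.$$

**Proof.** The variables $\mathcal D_\beta$ form a tight family. By symmetry the measure $\sin3\theta\,\hat\sigma(d\theta)$ annihilates $1$, $\tau$ and the first harmonics. Hence $\mathcal D_\beta\ge|\int G_\beta\sin3\theta\,d\hat\sigma|$. By (2) this Gaussian variable has variance at least $(\int\sin^23\theta\,d\hat\sigma)^2/8\pi$. This is bounded below, because $\hat\sigma$ concentrates near the normals $n_j$. So $\mathcal D_\beta\asymp1$, and the first assertion implies the order of $\Delta^W$.

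Only translations $z=O(\sqrt R)$ matter in $\Delta^W$, since $|RW\triangle(RW+z)|\ge cL\min\{|z|,L\}$.

Suppose first that $\beta\le(\log N)^2$. Use normal coordinates about $R\partial W$, whose Jacobian is $1+o(1)$ in the relevant strip. Theorem 2.8 gives, in probability,
$$|D\triangle(RW+\sqrt R\,z)|=\sqrt R\,\operatorname{Per}(RW)\Big(\int|X_N-z\cdot n|\,d\hat\sigma+o(1)\Big),$$
locally uniformly in $z$. This proves the first assertion.

By Lemma 2.3(i), the distance in area between $W$ and the nearest regular hexagon lies between two positive constants. The lower bound comes from the curved part of a corner. Since $\Delta^W=o(R^2)$, we get $\Delta^{\rm hex}\asymp R^2\asymp N\beta^{-2}$, which is the dominant term in this range.

Now let $\beta\ge(\log N)^2$. By Lemma 2.3(i), up to an area $o(1)$ the set $RW$ is a regular hexagon of side $2\beta R/\omega$, whose corners are rounded by the curve in Proposition 3.1(iii) with $R$ in place of $R'$. The six corners remove the area $\pi^2R^2/\omega$. So (1) gives
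$$\pi^2R^2/\omega^2=m_\beta+o(1),\qquad 2\beta R/\omega=\sqrt{(N+m_\beta)/3}+o(1).$$

By Proposition 3.1(iv), $R'/R\to1$ and $|m-m_\beta|=o(L\sqrt R)$. The side length $2\beta R/\omega$ therefore differs from $P/6$ by $o(\sqrt R)$. By (ii) and (iii), the neighbourhoods of the corners contribute $O\big((R\log N)^{3/2}+|m-m_\beta|\big)$ to the symmetric difference. This is $o(L\sqrt R)$, because $L/R\asymp\beta$. Hence, in probability,
$$\Delta^W=L\min_z\sum_j|\omega d_j-z\cdot n_j|+o(L\sqrt R).$$

As $\beta\to\infty$, the measure $\hat\sigma$ tends to the uniform distribution on the six normals. The minimum of $J/2$ over functions with prescribed values $X_j$ at these normals is $Q(X)/\omega$. So the values of $G_\beta$ at the normals converge, modulo translations, to the vector in Proposition 3.1(ii). The first assertion follows.

Finally, compare $D$ with $H$. The two differ by an area $O(m+L)$, and the sides of $H$ have length of order $L$. Therefore
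$$cL|d|-C(m+L)\le\Delta^{\rm hex}\le C(L|d|+m+L). \tag{19}$$
In addition $\Delta^{\rm hex}\ge cm$, because by (iii) the corners, rescaled by $R'$, converge to a strictly convex curve. Since $|d|\asymp m^{1/4}$ and $m\asymp N\beta^{-2}$, we obtain $\Delta^{\rm hex}\asymp m+Lm^{1/4}$, as claimed. □

At still lower temperatures the corners are too small to contribute.

**Theorem 3.3.** *Let $cN^{1/4}\le\beta\le\infty$, and suppose that $m\to\infty$ in probability. Then $\Delta^{\rm hex}\asymp N^{1/2}m^{1/4}$. In particular, if $\beta\ge7N^{1/4}$ and $r(N)\to\infty$, then*
$$\Delta^{\rm hex}\asymp N^{1/2}\,r(N)^{1/4}.$$
*For every $\eta>0$ there is $C_\eta$ such that, for all $N$ outside a set of upper density $\eta$, at least a fraction $1-\eta$ of the ground states satisfy*
$$C_\eta^{-1}N^{5/8}\le\Delta^{\rm hex}\le C_\eta N^{5/8}.$$

**Proof.** By Proposition 3.1 we have $m\le CL$ with probability tending to one, and $|d|\asymp m^{1/4}$. So (19) gives the first assertion, and Proposition 3.1(i) gives the second.

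As $N$ runs through the values with a given $\lceil\sqrt{12N-3}\rceil$, the number $r(N)$ decreases in unit steps from $L+O(1)$ to $O(1)$. Thus $r(N)/L$ is asymptotically equidistributed in $[0,1]$, and the last assertion follows. □

For $N=3k^2+3k+2$, the particle numbers for which [Sch] constructs ground states with deviation of order $N^{3/4}$, we have $r(N)=k-\frac5{12}$. Even for these $N$, a typical ground state deviates by only $\sim N^{5/8}$ particles.
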